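\documentclass{amsart}
\usepackage{amssymb,hyperref,geometry}
\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fp}{\mathfrak p}
\newcommand{\F}{\mathcal F}
\newcommand{\PP}{\mathbb P}
\newcommand{\e}{\mathbf e}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\tw}{\widetilde\omega}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\RE}{Re}
\DeclareMathOperator{\IM}{Im}

\title[Joint eigenfunctions up to the walls]{Joint eigenfunctions on symmetric spaces: $L^p$ bounds up to the walls}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Marshall's $L^p$ bounds for joint eigenfunctions on symmetric spaces of higher rank require the spectral parameter to stay in a cone away from the walls of the Weyl chamber. We remove this hypothesis, for all $2\le p\le\infty$ and with no logarithmic loss. The result covers irreducible spaces of compact type and compact quotients of those of noncompact type, apart from seven exceptional spaces and their duals, for which we obtain the range $p>7/2$. We also prove bilinear bounds conjectured by Y.~Zhang on most irreducible spaces, and deduce Strichartz estimates.
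\end{abstract}

\maketitle

\section{Introduction}

\subsection{Eigenfunctions on symmetric spaces}
The $L^p$ norms of Laplace eigenfunctions on a compact manifold are governed by Sogge's bounds \cite{Sog}. These are sharp on spheres, and their bilinear versions underlie the work of Burq, G\'erard and Tzvetkov \cite{BGT} on nonlinear Schr\"odinger equations. On a locally symmetric space of dimension $d$ and rank $r$, the natural objects are the joint eigenfunctions of all invariant differential operators. Such a function $f$ has a spectral parameter $\lambda$ in an $r$-dimensional space, and the expected bound on an irreducible space is
\begin{equation}\label{expected}
\|f\|_{L^p}\lesssim(1+|\lambda|)^{\sigma(p)}\|f\|_{L^2},\qquad
\sigma(p)=\begin{cases}
\frac{d-r}{2}\left(\frac12-\frac1p\right), & 2\le p\le p_c,\\[2pt]
\frac{d-r}{2}-\frac dp, & p_c\le p\le\infty,
\end{cases}
\end{equation}
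where $p_c=2(d+r)/(d-r)$.

We recall what is known. The case $p=\infty$ is in Sarnak's letter to Morawetz \cite{Sar}. Marshall \cite{Mar} proved \eqref{expected}, with a logarithmic loss at $p_c$, under the \emph{regularity hypothesis} that $\lambda/|\lambda|$ stays at a fixed distance from the walls of the Weyl chamber. He also showed that $\sigma(p)$ is optimal in compact type. Harris, Hou and Huang \cite{HHH} removed the logarithm in noncompact type under the same hypothesis, and proved the endpoint of Mockenhaupt's restriction theorem for regular orbits \cite{Moc}. Sharp pointwise bounds on spherical functions, uniform up to the walls, were obtained for complex groups by Brumley, Marshall, Matz and Peterson \cite{BMMP}. Langen \cite{Lan} gave bounds on the Dunkl kernel for regular parameters.

The regularity hypothesis is an obstacle in applications, because a solution of an evolution equation involves all spectral parameters. In his study of Schr\"odinger equations on compact symmetric spaces, Zhang \cite[Section 4]{Zha} conjectured a bilinear estimate for joint eigenfunctions. He pointed out that even its diagonal case, which is \eqref{expected} for $p=4$ and unrestricted $\lambda$, was open.

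\subsection{Main results}
Let $X$ be a simply connected irreducible symmetric space of compact or noncompact type. In the first case let $M=X$. In the second let $M=\Gamma\backslash X$, where $\Gamma$ is a torsion-free uniform lattice in the identity component of the isometry group. Let $\fa$ be a Cartan subspace and $W$ the Weyl group. Let $\psi_j$ be an orthonormal basis of joint eigenfunctions in $L^2(M)$, with parameters $\lambda_j\in\fa_{\mathbb C}$. For $\nu\in\fa$, let $\Pi_\nu$ be the orthogonal projection onto the span of the $\psi_j$ with $\dist(\RE\lambda_j,W\nu)\le1$.

We call $X$ \emph{excluded} if its restricted root system has type $E_6$, $E_7$, $E_8$ or $F_4$ and some multiplicity is odd. Up to duality these are the seven spaces EI, EII, EV, EVI, EVIII, EIX and FI.

\begin{thm}\label{main}
Suppose that $X$ is not excluded. Then for every $\nu\in\fa$ and every $2\le p\le\infty$,
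\begin{equation}\label{projector}
\|\Pi_\nu f\|_{L^p(M)}\le C_M(1+|\nu|)^{\sigma(p)}\|f\|_{L^2(M)}.
\end{equation}
In particular, \eqref{expected} holds for all joint eigenfunctions.
\end{thm}

The theorem applies to all classical spaces, including compact quotients of $\mathrm{SL}_n(\mathbb R)/\mathrm{SO}(n)$ and all Grassmannians, and to all compact simple Lie groups. The exponent cannot be lowered, by the examples in \cite{Mar,HHH}. On a product of spaces of compact type the bounds multiply, by Minkowski's inequality.

For the excluded spaces we obtain only part of the range. Let $2\tau$ be the least dimension of a nonzero orbit of the isotropy representation.

\begin{thm}\label{general}
For every $X$, the estimate \eqref{projector} holds when $p>2+2r/\tau$, with a constant depending also on $p$. For the excluded spaces this range contains $p>7/2$.
\end{thm}

Together the two theorems give Zhang's $L^4$ bound, with no loss, on all the spaces in his conjecture, namely those whose irreducible factors satisfy $d\ge3r$. We can also treat the full bilinear estimate on most irreducible spaces.

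\begin{thm}\label{bilinear}
Let $M$ be of compact type with $\tau\ge r$. Let $f_1,f_2$ be joint eigenfunctions with parameters $\nu_1,\nu_2$, and let $N=2+\min(|\nu_1|,|\nu_2|)$. Then
\[
\|f_1f_2\|_{L^2(M)}\lesssim N^{\frac d2-r}\|f_1\|_{L^2(M)}\|f_2\|_{L^2(M)}
\]
if $\tau>r$. The same holds with an extra factor $(\log N)^{1/2}$ if $\tau=r$.
\end{thm}

The condition $\tau\ge r$ fails only when the root system is classical and all multiplicities equal one. For those spaces we do not settle the off-diagonal case of the conjecture.

The proof of Theorem \ref{main} begins, as in \cite{Mar}, with a $TT^*$ argument and a decomposition of the kernel according to the distances to the walls. The difficulty is that such a cutoff spreads the spectrum. When $\lambda$ is near a wall, it reaches more singular parameters, where the Plancherel density is much smaller and the multiplier becomes too large. We therefore write the kernel as the image of a Dunkl differential-difference operator, and insert the cutoffs \emph{before} applying this operator. The supports are preserved, and the multiplier is multiplied by a polynomial of our choice. Ideally this polynomial would be the square root of the Plancherel density, which is possible for even multiplicities. For odd multiplicities we use products of two Vandermonde determinants. The singularity that remains is mild enough to be absorbed, as in the sub-mean value argument of Fefferman and Stein \cite{FS}.

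Section \ref{analysis} collects background and reduces the problem to the tangent space. Theorems \ref{main} and \ref{general} are proved in Section \ref{linear}, and Theorem \ref{bilinear} in Section \ref{bilin}. Section \ref{apps} contains applications.

Throughout, $\la x\ra=1+|x|$. The symbols $\lesssim$ and $\asymp$ denote inequalities up to constants that may depend on $M$ and on fixed exponents and cutoffs. The letter $n$ denotes a large order of decay.

\section{Analysis on symmetric spaces}\label{analysis}

\subsection{Structure theory}
Let $\fp\supset\fa$ be the tangent space of $X$ at the base point, with isotropy group $K$ and inner product $(\cdot,\cdot)$. We identify $\fa$ with its dual. Let $R$ be the system of indivisible restricted roots, with simple roots $\alpha_1,\dots,\alpha_r$. In terms of the multiplicities $m_\alpha$, put $k_\alpha=(m_\alpha+m_{2\alpha})/2$ and
\[
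\omega(x)=\prod_{\alpha>0}|\alpha(x)|^{k_\alpha},\qquad
\tw(x)=\prod_{\alpha>0}\la\alpha(x)\ra^{k_\alpha},\qquad
\gamma=\sum_{\alpha>0}k_\alpha=\frac{d-r}2 .
\]
We identify $K$-invariant functions on $\fp$ with $W$-invariant functions on $\fa$. Lebesgue measure on $\fp$ then becomes a multiple of $\omega^2dx$. The Euclidean Fourier transform on $\fp$ is written $\hat g$, and
\[
j_\xi(Y)=\int_Ke^{i(k\xi,Y)}\,dk .
\]
For $\xi,\zeta\in\fa$ we have $\dist(\xi,K\zeta)=\dist(\xi,W\zeta)$, and
\begin{equation}\label{volume}
\int_K\la\xi-k\zeta\ra^{-d-1}dk\lesssim\tw(\xi)^{-2}.
\end{equation}
Indeed, the left side is a $K$-invariant function of $\xi\in\fp$ with bounded integral, and it varies by a bounded factor on unit balls. The integral of $\omega^2$ over the unit ball of $\fa$ about $\xi$ is $\asymp\tw(\xi)^2$.

For $I\subset\{1,\dots,r\}$, let $\gamma_I$ be the sum of $k_\alpha$ over the positive roots in the span of $\{\alpha_j:j\in I\}$. Then $\tau=\gamma-\max\gamma_I$, the maximum being over proper subsets. If $I$ is nonempty and proper, Clerc's inequality \cite[Proposition 6.2]{Cle} states that $\gamma_I<\gamma|I|/r$.

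We shall decompose the chamber into boxes. For $h\in(0,\infty)^r$ and a positive root $\alpha=\sum n_j\alpha_j$, set
\begin{gather*}
h_\alpha=\sum n_jh_j,\qquad \omega_h=\prod_{\alpha>0}h_\alpha^{k_\alpha},\qquad [h]=h_1\cdots h_r,\\
\Omega_h=\{x: h_j/2\le\alpha_j(x)\le2h_j\text{ for all }j\},\qquad
\Big\|\sum c_j\alpha_j\Big\|_h=\max_jh_j|c_j| .
\end{gather*}
The unit ball of $\|\cdot\|_h$ is the box dual to $\Omega_h$. There is $\eps_1>0$ such that
\begin{equation}\label{spare}
\omega_h\gtrsim[h]^{\gamma/r-\eps_1}\qquad\text{when }\max_jh_j=1 .
\end{equation}
To see this, put $I(t)=\{j:h_j\le t\}$, which is a proper subset for $t<1$. Then $-\log\omega_h=\int_0^1\gamma_{I(t)}\,dt/t+O(1)$ and $-\log[h]=\int_0^1|I(t)|\,dt/t$, and Clerc's inequality applies.

\subsection{Duistermaat's formula of spherical functions}
We regard the spherical function $\varphi_\zeta$ as a function on $\fp$ through the exponential map. In noncompact type we use Harish-Chandra's parametrization, so that $|\IM\lambda_j|\le|\rho|$, where $\rho$ is half the sum of the positive roots with multiplicities. In compact type the parameter is the highest weight plus $\rho$.

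In noncompact type, Duistermaat \cite{Dui} constructed diffeomorphisms of $K$, depending analytically on $Y\in\fp$, which turn the Iwasawa projection into the orthogonal projection onto $\fa$. Changing variables in Harish-Chandra's integral gives
\begin{equation}\label{Dui}
\varphi_\zeta(Y)=\int_Ke^{i(k\zeta,Y)}B(Y,k)\,dk ,
\end{equation}
with $B$ real analytic and independent of $\zeta$. By analytic continuation from $Y$ to $iY$, a formula of the same form holds in compact type for $|Y|\le2r_0$, for some $r_0>0$ independent of $\zeta$. We take $2r_0$ smaller than the injectivity radius of $M$.

Let $\chi$ be smooth, $K$-invariant and supported in $|Y|\le r_0$, and let $|\IM\zeta|\le|\rho|$. Integration by parts in \eqref{Dui}, followed by \eqref{volume}, gives
\begin{equation}\label{sphFT}
\tw(\xi)^2\,|\widehat{\chi\varphi_\zeta}(\xi)|\lesssim_n\sum_{w\in W}\la\xi-w\RE\zeta\ra^{-n},\qquad\xi\in\fa .
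\end{equation}

\subsection{Spectral projectors}
Let $\mathcal M_Y$ be the spherical mean operator on $M$, which averages over the points $\exp_x(kY)$, $k\in K$. Thus $\mathcal M_Y\psi_j=\varphi_{\lambda_j}(Y)\psi_j$. Let $J$ be the Jacobian of the exponential map.

We use the Paley--Wiener theorems of Gangolli \cite{Gan} and \'Olafsson--Schlichtkrull \cite[Theorem 4.2]{OS}. They say that for small $\eps$, a $W$-invariant function in the Paley--Wiener space of exponential type $\eps$ is the multiplier of convolution with a smooth $K$-invariant kernel supported in the ball of radius $\eps$. Fix a Paley--Wiener function $H$ of type one with $H\ge0$ on $\fa$ and $H(0)=1$. Let $S_\nu$ be the operator with multiplier
\[
H_\nu(\zeta)=\sum_{w\in W}H(\eps(w\zeta-\nu)).
\]
If $\psi_j$ lies in the range of $\Pi_\nu$, then one term of $H_\nu(\lambda_j)$ equals $1+O(\eps)$ and the others have real part at least $-O(\eps)$. We fix $\eps\le r_0/4$ so small that $|H_\nu(\lambda_j)|\ge1/2$. Then $T_\nu=S_\nu S_\nu^*$ satisfies
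\begin{equation}\label{majorant}
\|\Pi_\nu f\|_2^2\le4\la T_\nu f,f\ra .
\end{equation}
We have $T_\nu=\int_\fp\mathcal K_\nu(Y)J(Y)\mathcal M_Y\,dY$, where $\mathcal K_\nu$ is supported in $|Y|\le r_0/2$. On the ball $|Y|\le r_0$ it is given by $\mathcal K_\nu=\int|H_\nu(\zeta)|^2\,\overline{\varphi_\zeta}\,d\mathfrak m(\zeta)$. Here $\mathfrak m$ is the Plancherel measure of $X$, whose mass on the unit ball about $\zeta$ is $O(\tw(\zeta)^2)$. Using \eqref{sphFT} for the second inequality, we obtain
\begin{equation}\label{kernel}
\|\mathcal K_\nu\|_\infty\lesssim\la\nu\ra^{2\gamma},\qquad
\big|(J\overline{\mathcal K_\nu})^\wedge(\xi)\big|\lesssim_n\sum_{w\in W}\la\xi-w\nu\ra^{-n}.
\end{equation}
The first inequality gives \eqref{projector} for $p=\infty$.

Fix a radial cutoff $\chi_0$, supported in $|Y|\le r_0$ and equal to $1$ on $|Y|\le r_0/2$.

\begin{lem}\label{reduction}
For $f_1,f_2\in L^2(M)$, define the $K$-invariant function $g(Y)=\chi_0(Y)\la\mathcal M_Yf_1,f_2\ra$ on $\fp$. Then
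\begin{gather}
\|g\|_{L^1(\fp)}\lesssim\|f_1\|_1\|f_2\|_1,\qquad\|\hat g\|_{L^1(\fp)}\lesssim\|f_1\|_2\|f_2\|_2,\label{red1}\\
\omega(\xi)^2|\hat g(\xi)|\lesssim_n\sum_j|\la f_1,\psi_j\ra\la f_2,\psi_j\ra|\sum_{w\in W}\la\xi-w\RE\lambda_j\ra^{-n},\label{red2}\\
|\la T_\nu f_1,f_2\ra|\lesssim_n\int_\fa\la\xi-\nu\ra^{-n}\omega(\xi)^2|\hat g(\xi)|\,d\xi .\label{red3}
\end{gather}
\end{lem}
\begin{proof}
The bound on $\|g\|_1$ is integration in normal coordinates. Expanding in eigenfunctions and using \eqref{sphFT} gives \eqref{red2}, and integrating \eqref{red2} over $\fa$ gives the bound on $\|\hat g\|_1$. Finally $\la T_\nu f_1,f_2\ra=\int_\fp J\mathcal K_\nu g$, so \eqref{red3} follows from Parseval's identity and \eqref{kernel}.
\end{proof}

\subsection{The Dunkl transform}
We recall some standard facts from \cite{dJ93,ADH}. They hold for any reduced root system $R$ in a Euclidean space $\fa$, which $R$ need not span, and any invariant $k\ge0$. The Dunkl operators
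\[
D_\xi f(x)=\partial_\xi f(x)+\sum_{\alpha>0}k_\alpha\,\alpha(\xi)\,\frac{f(x)-f(s_\alpha x)}{\alpha(x)}
\]
commute, are $W$-equivariant, and are skew-symmetric for $\omega^2dx$. They preserve the property of being supported in a given closed $W$-invariant set. If $\chi$ is $W$-invariant, then $D_\xi(\chi f)=\chi D_\xi f+(\partial_\xi\chi)f$.

The Dunkl kernel $E_\lambda$ is the solution of $D_\xi E_\lambda=i(\lambda,\xi)E_\lambda$ with $E_\lambda(0)=1$. It satisfies $E_\lambda(x)=E_x(\lambda)=E_{w\lambda}(wx)$ and $E_\lambda(tx)=E_{t\lambda}(x)$. The transform $\F f(\lambda)=c\int f\,\overline{E_\lambda}\,\omega^2dx$ preserves the Schwartz space and is unitary on $L^2(\omega^2)$. It turns $D_\xi$ into multiplication by $i(\xi,\cdot)$, and multiplication by $(\xi,\cdot)$ into $iD_\xi$. The on-diagonal bound for the Dunkl heat kernel \cite[Sections 3--4]{ADH} reads
\begin{equation}\label{heat}
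\int_\fa e^{-|x|^2}|E_\lambda(x)|^2\omega(x)^2dx\lesssim\tw(\lambda)^{-2}.
\end{equation}
When $(R,k)$ comes from $X$, we have $j_\lambda=|W|^{-1}\sum_wE_{w\lambda}$ on $\fa$ \cite{dJ06}. Hence $\F g$ is a constant multiple of $\hat g$ for invariant $g$.

\begin{lem}\label{multiplication}
Let $\varrho\ge1$ be $W$-invariant and $1$-Lipschitz, and let $\chi,f\in C_c^\infty(\fa)$. Then
\[
\|\varrho^n\F(\chi f)\|_{L^2(\omega^2)}\le C\|\varrho^n\F f\|_{L^2(\omega^2)},
\]
with $C$ independent of $\varrho$ and $f$.
\end{lem}
\begin{proof}
After mollification we may assume that $\varrho$ is smooth. The function $F_t=\F(e^{it(y,\cdot)}f)$ solves $\partial_tF_t=-D_yF_t$. The product rule and skew-symmetry give
\[
\Big|\frac d{dt}\|\varrho^nF_t\|\Big|\le n|y|\,\|\varrho^{n-1}F_t\| .
\]
By induction on $n$, we get $\|\varrho^nF_1\|\lesssim\la y\ra^n\|\varrho^nF_0\|$. Now write $\chi$ as a Euclidean Fourier integral in $y$.
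\end{proof}

\section{Linear estimates}\label{linear}

\subsection{An inequality for invariant functions}
Theorem \ref{main} will follow from Lemma \ref{reduction} and the next proposition.

\begin{prop}\label{radial}
Suppose that $X$ is not excluded, and fix $0\le\kappa<1$ and $b\ge0$. Let $g$ be a bounded, compactly supported, $K$-invariant function on $\fp$ such that
\[
\|g\|_{L^1(\fp)}\le\mathsf A,\qquad
\int_S\la\xi\ra^{-b}\omega(\xi)^2|\hat g(\xi)|\,d\xi\le\mathsf B\,|S|^\kappa
\]
for every $S\subset\fa$ of finite measure. Then for all $\lambda\in\fa$,
\[
\omega(\lambda)^2|\hat g(\lambda)|\lesssim\big(\la\lambda\ra^\gamma\mathsf A\big)^{\vartheta}\big(\la\lambda\ra^b\mathsf B\big)^{1-\vartheta},\qquad
\vartheta=\frac{r(1-\kappa)}{r(1-\kappa)+\gamma}.
\]
\end{prop}

The proof uses an expansion of $E_\lambda$ in plane waves on each box $\Omega_h$, and a polynomial that imitates $\omega$. We construct these in turn.

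\subsection{Plane waves}
Put
\[
A_h(\lambda)=\prod_{\alpha>0}\big(|\alpha(\lambda)|+h_\alpha^{-1}\big)^{-k_\alpha}.
\]
The first-order system for $\omega E_\lambda$ that appears below was used for regular parameters by de Jeu and R\"osler \cite{dJR}.

\begin{lem}\label{waves}
For every $h$ and $\lambda$ there are complex measures $\mu_w$, $w\in W$, on the span of $R$ such that
\[
\omega(x)E_\lambda(x)=\sum_{w\in W}\int e^{i(w\lambda+\eta,x)}\,d\mu_w(\eta)\qquad(x\in\Omega_h)
\]
and, for every $n$,
\[
\int(1+\|\eta\|_h)^n\,d|\mu_w|(\eta)\lesssim_nA_h(w\lambda).
\]
The constants do not depend on $h$ or $\lambda$.
\end{lem}
\begin{proof}
We use induction on the rank, for all reduced root systems and all $k\ge0$. The construction will depend measurably on $\lambda$. Rank zero is trivial. Directions orthogonal to $R$ contribute an exponential factor to $E_\lambda$, so we may assume that $R$ spans $\fa$. By scaling we may assume that $\max_jh_j=h_{j_0}=1$.

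Let $R_0$ be generated by the $\alpha_j$ with $j\ne j_0$, and give the index $0$ to all objects attached to $R_0$. Write $\omega=\omega_0\omega_1$. The set
\[
U=\{x:\alpha(x)>0\text{ for all positive }\alpha\notin R_0\}
\]
is $W_0$-invariant, and $\Omega_h$ lies in a compact subset of $U$ that does not depend on $h$. On $U$ the function $\omega_1$ is smooth and $W_0$-invariant. Since $E_{w\lambda}(s_\alpha x)=E_{s_\alpha w\lambda}(x)$, the functions $v_w=\omega_1E_{w\lambda}$ satisfy
\begin{equation}\label{system}
D^0_\xi v_w=i(w\lambda,\xi)v_w+\sum_{\alpha>0,\ \alpha\notin R_0}k_\alpha\frac{\alpha(\xi)}{\alpha(x)}\,v_{s_\alpha w}.
\end{equation}

Let $\varrho(\eta)=1+\dist(\eta,W\lambda)$. We claim that for all $\chi\in C_c^\infty(U)$, all $w$ and all $n$,
\begin{equation}\label{localization}
\|\varrho^n\F_0(\chi v_w)\|_{L^2(\omega_0^2)}\lesssim_{\chi,n}\tw(\lambda)^{-1}.
\end{equation}
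For $n=0$ this follows from \eqref{heat}. Suppose that it holds for $n$, and let $\chi$ be $W_0$-invariant. By \eqref{system}, the function $(\eta-w\lambda,\xi)\F_0(\chi v_w)(\eta)$ is a finite sum of terms $\F_0(\chi'v_{w'})(\eta)$, with $\chi'\in C_c^\infty(U)$ independent of $\lambda$. Since $\varrho(\eta)\le\la\eta-w\lambda\ra$, we obtain \eqref{localization} for $n+1$ and invariant $\chi$. Lemma \ref{multiplication}, applied to $R_0$, extends it to all $\chi$.

Take $\chi=1$ on the compact set above, and put $F=\F_0(\chi\omega_1E_\lambda)$. On $\Omega_h$, the inversion formula gives
\[
\omega E_\lambda=c\int\omega_0E^0_\eta\;F(\eta)\,\omega_0(\eta)^2d\eta .
\]
Partition $\fa$ into cells according to the nearest point $w\lambda$, and expand each $\omega_0E^0_\eta$ by the induction hypothesis. The cell of $w\lambda$ and an element $w_0\in W_0$ produce plane waves with frequencies
\[
w_0w\lambda+\big(w_0(\eta-w\lambda)+\eta'\big),
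\]
where $\eta'$ is the variable of the inductive measure. The $\|\cdot\|_h$ norm of the bracket is $O(\varrho(\eta)+\|\eta'\|_h)$. Put $\lambda'=w_0w\lambda$. Since $h_\alpha\lesssim1$, on this cell we have
\[
A^0_h(w_0\eta)\,\omega_0(\eta)\lesssim\varrho(\eta)^{2\gamma}A^0_h(\lambda')\,\tw_0(\lambda').
\]
The $n$th moment of the resulting measure is therefore at most a constant times
\[
A_h^0(\lambda')\,\tw_0(\lambda')\int\varrho^{n+2\gamma}|F|\,\omega_0\,d\eta
\lesssim A^0_h(\lambda')\,\frac{\tw_0(\lambda')}{\tw(\lambda')},
\]
by the Cauchy--Schwarz inequality and \eqref{localization}. The right side is $\asymp A_h(\lambda')$, because $h_\alpha\asymp1$ for $\alpha\notin R_0$.
\end{proof}

Taking $h_j=\alpha_j(x)$ shows that $|E_\nu(x)|\lesssim\sum_w\prod_{\alpha>0}(1+|\alpha(w\nu)\alpha(x)|)^{-k_\alpha}$. For the spherical functions of complex groups, this bound is due to \cite{BMMP}. We need only its consequence
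\begin{equation}\label{pointwise}
\omega(\nu)|j_\nu(x)|\lesssim\prod_{\alpha>0}\big(|\alpha(x)|+|\nu|^{-1}\big)^{-k_\alpha}.
\end{equation}

\subsection{Polynomial weights}
Fix $h$ and $\lambda$. Let $\PP=\PP_{h,\lambda}$ be the probability measure on $\fa$ whose density is a constant multiple of $[h](1+\|\nu-\lambda\|_h)^{-n}$. Number the simple roots so that $h_1\le\dots\le h_r$. The \emph{leading index} $\ell(\beta)$ of a root $\beta$ is the least $j$ with $(\beta,\alpha_j)\ne0$. Put $\beta^*=|\beta(\lambda)|+h_{\ell(\beta)}^{-1}$, so that
\begin{equation}\label{upper}
|\beta(\nu)|\lesssim\beta^*(1+\|\nu-\lambda\|_h).
\end{equation}

\begin{lem}\label{moments}
Let $\mathcal R$ be a set of roots, no three of which have the same leading index. Let $0<a<1$ and $C\ge0$. If $n$ is large enough, then
\[
\int(1+\|\nu-\lambda\|_h)^C\prod_{\beta\in\mathcal R}|\beta(\nu)|^{-a/2}\,d\PP(\nu)\lesssim\prod_{\beta\in\mathcal R}(\beta^*)^{-a/2}.
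\]
\end{lem}
\begin{proof}
We first average the product over the box $\nu=\lambda+\sum c_j\alpha_j/h_j$, $|c_j|\le1$. If $|\beta(\lambda)|$ exceeds a large multiple of $h_{\ell(\beta)}^{-1}$, then $|\beta(\nu)|\asymp\beta^*$ on the box, and we remove this factor. For the other roots, $\beta^*\asymp h_{\ell(\beta)}^{-1}$.

Integrate in $c_1,c_2,\dots$ in this order. When we reach $c_j$, the only remaining factors that involve it are those with leading index $j$, and there are at most two of them. Since $\int_{-1}^1|c-y|^{-a/2}|c-y'|^{-a/2}dc$ is bounded uniformly in $y,y'$, the average is $\lesssim\prod(\beta^*)^{-a/2}$.

Now apply this with $2^{-l}h$ in place of $h$, which can only increase $\beta^*$, and sum over $l\ge0$.
\end{proof}

For distinct real numbers $x_1,\dots,x_m$, let $\Delta_I$ be the Vandermonde determinant of $(x_i)_{i\in I}$, and let $\Delta$ be that of all the $x_i$. In the next lemma, $I$ runs over subsets of size $\lceil m/2\rceil$, and $\mathcal P$ runs over families of $\lfloor m/2\rfloor$ disjoint pairs of indices.

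\begin{lem}\label{Cauchy}
We have
\begin{equation}\label{CauchyA}
\max_I\frac{\Delta_I^2\Delta_{I^c}^2}{|\Delta|}\asymp\max_{\mathcal P}\prod_{\{i,j\}\in\mathcal P}\frac1{|x_i-x_j|}.
\end{equation}
If all $x_i$ are positive, then also
\begin{equation}\label{CauchyD}
\max_I\frac{\Delta_I^2\Delta_{I^c}^2}{|\Delta|}\prod_{j\in I^c}x_j\asymp\max_{\mathcal P}\prod_{\{i,j\}\in\mathcal P}\frac{\max(x_i,x_j)}{|x_i-x_j|}.
\end{equation}
\end{lem}
\begin{proof}
For even $m$, Cauchy's determinant formula says that
\[
\frac{\Delta_I^2\Delta_{I^c}^2}{|\Delta|}=\Big|\det\Big(\frac1{x_i-x_j}\Big)_{i\in I,\,j\in I^c}\Big| .
\]
Expanding the determinant gives both upper bounds. For odd $m$, add a point $x_{m+1}$ to $I^c$ and let it tend to $+\infty$.

For the lower bounds, assume that $x_1<\dots<x_m$ and let $I$ consist of the odd indices. Let $\delta(i,j)=|x_i-x_j|$ in the case of \eqref{CauchyA}, and $\delta(i,j)=1-e^{-|\log x_i-\log x_j|}$ in the case of \eqref{CauchyD}. In both cases $\delta$ is a metric, the right side is $\max_{\mathcal P}\prod\delta(i,j)^{-1}$, and the term of $I$ on the left is
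\[
P=\prod_{i<j}\delta(i,j)^{(-1)^{j-i}}.
\]
In the second case this holds because the powers of each $x_j$ cancel.

The least distance is attained by an adjacent pair $\{j,j+1\}$. For any other $i$, the ratio $\delta(i,j)/\delta(i,j+1)$ lies in $[1/2,2]$, and these two distances have opposite exponents in $P$. Hence $P\asymp\delta(j,j+1)^{-1}P'$, where $P'$ is the same product for the remaining points.

On the other hand, any $\mathcal P$ can be modified to contain $\{j,j+1\}$, while its product of distances increases by a factor of at most $3$. Indeed,
\[
\delta(j,j+1)\,\delta(i,i')\le3\,\delta(j,i)\,\delta(j+1,i'),
\]
and the case in which $j$ or $j+1$ is unpaired is immediate. Induction on $m$ completes the proof.
\end{proof}

Set $\theta_h(\lambda)=\omega(\lambda)A_h(\lambda)$. This is a product, over the positive roots, of factors that are at most $1$.

\begin{lem}\label{weight}
Suppose that $X$ is not excluded. There is a real homogeneous polynomial $q$ of degree at most $\gamma$ such that the $W$-invariant functions
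\[
Q=\max_{w\in W}|q\circ w|,\qquad Z=Q/\omega
\]
have the following properties. First, $Z(\nu)\gtrsim|\nu|^{\deg q-\gamma}$. Second, for $0<a<1$ and large $n$,
\begin{equation}\label{weightbound}
\theta_h(\lambda)\Big(\int Z^a\,d\PP_{h,\lambda}\Big)^{1/a}\lesssim Z(\lambda)
\end{equation}
for all $h$ and all regular $\lambda$.
\end{lem}
\begin{proof}
Call a root \emph{odd} if $2k_\alpha$ is odd. We take $q=q_0\prod_{\alpha>0}\alpha^{\lfloor k_\alpha\rfloor}$, so that
\[
Z^2=\max_w|q_0\circ w|^2\prod_{\alpha>0\text{ odd}}|\alpha|^{-1}.
\]
The odd roots form a union of $W$-orbits, and the classification leaves the six cases below. In each, the degree bound and the lower bound for $Z$ are evident from the formula for $Z$, so we only check \eqref{weightbound}. For classical systems we use the standard coordinates $\nu_i$ and ignore the lengths of the roots. Every root then has at most two nonzero coordinates.

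\smallskip\noindent\emph{Case I: there are no odd roots.} Take $q_0=1$, so that $Z=1$.

\smallskip\noindent\emph{Case II: $R$ has type $B$ or $C$, and the odd roots are the $\pm\e_i$.} Take $q_0=1$, so that $Z^2\asymp\prod|\nu_i|^{-1}$. A simple root is orthogonal to all but at most two of the $\e_i$. Thus Lemma \ref{moments} applies, and \eqref{weightbound} follows from $\beta^*\ge|\beta(\lambda)|$.

\smallskip\noindent\emph{Case III: $R$ has type $A$, and all roots are odd.} Take $q_0=\Delta_I\Delta_{I^c}$ in the variables $x_i=\nu_i$. By \eqref{CauchyA},
\[
Z^2\asymp\max_{\mathcal P}\prod_{\{i,j\}\in\mathcal P}|\nu_i-\nu_j|^{-1}.
\]
A simple root meets at most two pairs of $\mathcal P$, so we conclude as in Case II.

\smallskip\noindent\emph{Case IV: $R$ has type $G_2$, and all roots are odd.} Take $q_0=|\nu|^2$. At most one positive root is much smaller than $|\nu|$ at a given $\nu$. Hence $Z^2\asymp\max|\beta\beta'|^{-1}$, the maximum being over orthogonal pairs of roots. We conclude as before.

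\smallskip\noindent\emph{Case V: $R$ has type $B$, $C$ or $D$, and the odd roots are the $\pm\e_i\pm\e_j$.} Take $q_0=\Delta_I\Delta_{I^c}\prod_{j\in I^c}\nu_j$, with the determinants formed from $x_i=\nu_i^2$. By \eqref{CauchyD},
\begin{equation}\label{ZD}
Z^2\asymp\max_{\mathcal P}\prod_{\{i,j\}\in\mathcal P}\max\Big(\Big|\frac{\nu_i+\nu_j}{\nu_i-\nu_j}\Big|,\Big|\frac{\nu_i-\nu_j}{\nu_i+\nu_j}\Big|\Big).
\end{equation}
Fix $\mathcal P$, and for each of its pairs fix one of the two quotients $\beta'/\beta$. Lemma \ref{moments} applies to the denominators. Together with \eqref{upper}, it bounds the $L^a(\PP)$ quasi-norm of $\prod|\beta'/\beta|^{1/2}$ by $\prod(\beta'^*/\beta^*)^{1/2}$.

If $\ell(\beta')\ge\ell(\beta)$, then $\beta'^*/\beta^*\le\max(1,|\beta'(\lambda)/\beta(\lambda)|)$. If $\ell(\beta')<\ell(\beta)$, then the simple root $\alpha_{\ell(\beta')}$ is orthogonal to $\beta$ but not to $\beta'$, so it equals $\pm\beta'$. The factor of $\theta_h(\lambda)$ belonging to this root is at most $(|\beta'(\lambda)|/\beta'^*)^{1/2}$. Multiplying by it reduces $(\beta'^*/\beta^*)^{1/2}$ to at most $|\beta'(\lambda)/\beta(\lambda)|^{1/2}$. Distinct pairs use distinct factors of $\theta_h(\lambda)$, so \eqref{weightbound} follows from \eqref{ZD}.

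\smallskip\noindent\emph{Case VI: $R$ has type $B$ or $C$, and all roots are odd.} Take the same $q_0$ as in Case V. Then $Z^2$ is comparable to the right side of \eqref{ZD} times $\prod|\nu_i|^{-1}$. For a pair $\{i,j\}$, consider the four roots $\e_i,\e_j,\e_i\pm\e_j$. For any two of them, the larger absolute value at $\nu$ is $\asymp|(\nu_i,\nu_j)|$. It follows that
\[
Z^2\asymp\max_{\mathcal P}\ |\nu_l|^{-1}\prod_{\{i,j\}\in\mathcal P}\ \max_\beta\frac1{|(\nu_i,\nu_j)|\,|\beta(\nu)|}.
\]
Here $\beta$ runs over the four roots, and the factor $|\nu_l|^{-1}$ is present only if there is an unpaired index $l$. For a given $\beta$ and any other $\beta'$ among the four, we have
\[
\frac1{|(\nu_i,\nu_j)|\,|\beta(\nu)|}\lesssim\frac1{|\beta(\nu)\beta'(\nu)|}\lesssim\max_{\beta''}\frac1{|(\nu_i,\nu_j)|\,|\beta''(\nu)|}.
\]
Consider the first simple root with a nonzero projection to the plane of $\e_i,\e_j$. Exactly one of the four roots is orthogonal to it. We can therefore choose $\beta'$ so that $\ell(\beta')\ne\ell(\beta)$. A simple root meets at most two of the pairs and the unpaired index, so no three of the chosen roots, $\e_l$ included, share a leading index. Apply the first inequality at $\nu$, then Lemma \ref{moments}, and then the second inequality at $\lambda$. This gives \eqref{weightbound}.
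\end{proof}

\begin{rem}
This lemma is the only place where the excluded spaces are ruled out. In types $E$ and $F$, a line in a root direction can cross three or more mutually orthogonal walls at a single point. We have not constructed a polynomial satisfying \eqref{weightbound} there.
\end{rem}

\subsection{Proof of Proposition \ref{radial}}
Fix $N\ge1$. Choose a real radial $\phi\in C_c^\infty(\fp)$, supported in the unit ball, with $|\hat\phi|\ge1$ on the unit ball. Put
\[
\phi_N=N^d\phi(N\,\cdot),\qquad g_N=g*\phi_N,\qquad u=\omega^2|\widehat{g_N}| .
\]
It suffices to show that $u(\lambda)\lesssim(N^\gamma\mathsf A)^\vartheta(N^b\mathsf B)^{1-\vartheta}$ for regular $\lambda$ with $|\lambda|\le N$. We write $\Phi(\nu)$ for any function that decays faster than every power of $\la\nu/N\ra$, uniformly in $N$.

\smallskip\noindent\emph{Step 1: decomposition.} Let $\lambda$ be any regular point. Replacing $q$ by some $q\circ w$, we may assume that $|q(\lambda)|=Q(\lambda)$. Then
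\[
Q(\lambda)|\widehat{g_N}(\lambda)|=c\,\Big|\int_\fa\big(q(-iD)g_N\big)\,\overline{E_\lambda}\,\omega^2dx\Big| .
\]
Move each chamber to the positive one by an element of $W$. This replaces $q$ and $\lambda$ by $W$-translates. On the positive chamber, insert a partition of unity $\sum_h\chi_h$, where $h\in(2^{\mathbb Z})^r$ and $\chi_h=\prod_j\chi(\alpha_j(x)/h_j)$ is supported in $\Omega_h$. Then expand the Dunkl kernel by Lemma \ref{waves}. For each $h$ we obtain a bounded number of terms
\[
\mathcal I=\int_\fa\big(q'(-iD)g_N\big)\,\overline F\,\omega^2dx,\qquad
F(x)=\frac{\chi_h(x)}{\omega(x)}\int e^{i(\lambda'+\eta,x)}\,d\mu(\eta).
\]
Here $q'$ is a $W$-translate of $q$, the point $\lambda'$ lies in $W\lambda$, and all moments of $\mu$ are $O(A_h(\lambda'))$.

To compute $\F F(\nu)$, expand $\omega E_\nu$ by Lemma \ref{waves} as well. The Euclidean Fourier transform of $\chi_h$ is $O([h](1+\|\cdot\|_h)^{-n})$, and $A_h(w\nu)\le\omega(\nu)^{-1}$. Hence
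\[
\omega(\nu)|\F F(\nu)|\lesssim A_h(\lambda')\,[h]\sum_{w\in W}(1+\|w\nu-\lambda'\|_h)^{-n}.
\]
With $\PP=\PP_{h,\lambda'}$, every $W$-invariant function $G\ge0$ therefore satisfies
\begin{equation}\label{test}
\int G\,|\F F|\,\omega\,d\nu\lesssim A_h(\lambda')\int G\,d\PP .
\end{equation}

\smallskip\noindent\emph{Step 2: two bounds for each term.} Plancherel's theorem and \eqref{test} give
\[
|\mathcal I|\lesssim A_h(\lambda')\int Q\,\omega\,|\widehat{g_N}|\,d\PP=A_h(\lambda')\int Zu\,d\PP .
\]

For the second bound, let $F_1$ be the $W$-average of $q'(-iD)F$. It is supported in $W\Omega_h$, and we view it as a $K$-invariant function on $\fp$. Then $\mathcal I=c\int_\fp g\,\overline{F_1*\phi_N}$. If $x$ lies in the closed positive chamber and in the support of $F_1*\phi_N$, then $\dist(x,\Omega_h)\le1/N$. Thus $\alpha(x)+1/N\gtrsim h_\alpha$ for all $\alpha>0$, and \eqref{pointwise} gives
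\[
\omega(\nu)|j_\nu(x)|\lesssim\la\nu/N\ra^\gamma\omega_h^{-1}.
\]
Fourier inversion and \eqref{test} now yield $\|F_1*\phi_N\|_\infty\lesssim\omega_h^{-1}A_h(\lambda')\int Q\Phi\,d\PP$.

Combining the two bounds, we obtain
\begin{equation}\label{basic}
u(\lambda)\lesssim\sum_h\sum_{\lambda'\in W\lambda}\frac{\theta_h(\lambda')}{Z(\lambda')}\min\Big\{\int Zu\,d\PP,\ \frac{\mathsf A}{\omega_h}\int Z\omega\Phi\,d\PP\Big\}.
\end{equation}

\smallskip\noindent\emph{Step 3: removing the singular weight.} Let $r'=r(1-\kappa)$. Fix $\eps>0$ so small that $(1-\eps)r'>\eps\gamma$ and $2\eps|R|\gamma<1$. Set
\[
V=(N^{\gamma-\deg q}Z)^\eps,\qquad \mathsf S=\sup_{\nu\text{ regular}}V(\nu)u(\nu).
\]
By Lemma \ref{weight}, we have $V\gtrsim1$ on $|\nu|\le N$. Since $Q\lesssim|\nu|^{\deg q}$, we also have
\begin{equation}\label{V}
V\lesssim\la\nu/N\ra^\gamma(N^\gamma/\omega)^\eps .
\end{equation}
In particular $\mathsf S$ is finite, and it suffices to bound $\mathsf S$.

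Let $s=(1-\eps/2)/(1-\eps)>1$, with conjugate exponent $s'$. We take the order $n$ in the definition of $\PP$ large in terms of $\eps$. By \eqref{weightbound} with $a=1-\eps/2$, and since $\theta_h\le1$,
\[
\theta_h(\lambda')\,\|Z^{1-\eps}\|_{L^s(\PP)}\lesssim Z(\lambda')^{1-\eps}.
\]
Multiply \eqref{basic} by $V(\lambda)=V(\lambda')$ and apply H\"older's inequality. The result is
\begin{equation}\label{Holder}
V(\lambda)u(\lambda)\lesssim\sum_{h,\lambda'}\min\Big\{\|Vu\|_{L^{s'}(\PP)},\ \frac{\mathsf A}{\omega_h}\|V\omega\Phi\|_{L^{s'}(\PP)}\Big\}.
\end{equation}

Let $z=\min\big(1,N^{-\gamma}\prod_{\alpha>0}(\alpha^*)^{k_\alpha}\big)$, where $\alpha^*$ is formed from $h$ and $\lambda'$. By \eqref{V}, we have $V\omega\Phi\lesssim N^\gamma\min(1,\omega/N^\gamma)^{1-\eps}$. Hence \eqref{upper} gives
\[
\|V\omega\Phi\|_{L^{s'}(\PP)}\lesssim N^\gamma z^{1-\eps}.
\]
Next, \eqref{V}, H\"older's inequality over the positive roots, and Lemma \ref{moments} for single roots give $\int V\Phi\,d\PP\lesssim z^{-\eps}$. We have $u\le\Phi u_0$ with $u_0=N^b\la\nu\ra^{-b}\omega^2|\hat g|$. The hypothesis on $\hat g$, applied to the boxes $\|\nu-\lambda'\|_h\le2^l$, gives $\int u_0\,d\PP\lesssim N^b\mathsf B[h]^{1-\kappa}$. With $c=1/(2s')$, the Cauchy--Schwarz inequality yields
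\[
\|Vu\|_{L^{s'}(\PP)}\le\mathsf S^{1-c}\Big(\int(Vu)^{1/2}d\PP\Big)^{2c}\lesssim\mathsf S^{1-c}\big(N^b\mathsf B\,[h]^{1-\kappa}z^{-\eps}\big)^c .
\]

\smallskip\noindent\emph{Step 4: summation.} Put $\mathsf a=N^\gamma\mathsf A$ and $\mathsf b=\mathsf S^{1-c}(N^b\mathsf B)^c$. For any $t\in[0,1]$, each term of \eqref{Holder} is at most a constant times
\begin{equation}\label{term}
\mathsf a^t\,\mathsf b^{1-t}\,\omega_h^{-t}\,[h]^{c(1-\kappa)(1-t)}\,z^{t(1-\eps)-c\eps(1-t)}.
\end{equation}
Define $t_0\in(0,1)$ by $t_0\gamma=cr'(1-t_0)$. At $t=t_0$ the exponent of $z$ is positive, by the choice of $\eps$. We may therefore drop the power of $z$ for $t$ near $t_0$.

Write $h=\delta h'$ with $\max_jh'_j=1$. By \eqref{spare},
\[
\omega_{h'}^{-t_0}[h']^{c(1-\kappa)(1-t_0)}=\big(\omega_{h'}^{-1}[h']^{\gamma/r}\big)^{t_0}\lesssim[h']^{t_0\eps_1}.
\]
So for $t=t_0\pm\eps_2$, with $\eps_2>0$ small, \eqref{term} is at most a constant times
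\[
\mathsf a^{t_0}\mathsf b^{1-t_0}\Big(\frac{\mathsf a}{\mathsf b}\,\delta^{-\gamma-cr'}\Big)^{\pm\eps_2}[h']^{t_0\eps_1/2}.
\]
Choose the better sign for each $\delta$. The sums over the dyadic parameters $\delta$ and $h'$ then converge, uniformly in $\mathsf a$ and $\mathsf b$. Taking the supremum over $\lambda$ gives $\mathsf S\lesssim\mathsf a^{t_0}\mathsf b^{1-t_0}$. Since $\mathsf S$ is finite, this means that
\[
\mathsf S^{\,t_0+c(1-t_0)}\lesssim(N^\gamma\mathsf A)^{t_0}(N^b\mathsf B)^{c(1-t_0)}.
\]
Finally $t_0/(t_0+c(1-t_0))=r'/(r'+\gamma)=\vartheta$, which completes the proof. \qed

\subsection{Proof of Theorem \ref{main}}
The cases $p=2$ and $p=\infty$ are known, so by interpolation we may assume that $p=p_c$. Let $\vartheta=2r/(d+r)$. Then $1/p=(1-\vartheta)/2$ and $2\sigma(p)=\gamma\vartheta$.

First apply Proposition \ref{radial} with $\kappa=b=0$ to the function $g$ of Lemma \ref{reduction}, with $f_1=f_2=f$. By \eqref{majorant}, \eqref{red1} and \eqref{red3},
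\begin{equation}\label{Nash}
\|\Pi_\nu f\|_2\lesssim\la\nu\ra^{\gamma\vartheta/2}\,\mathcal N(f),\qquad\mathcal N(f)=\|f\|_1^\vartheta\|f\|_2^{1-\vartheta},
\end{equation}
uniformly in $\nu$. This is the restricted type form of the endpoint estimate.

To reach the strong type, we feed \eqref{Nash} back into the proposition, following an idea of Bak and Seeger \cite{BS}. Summing \eqref{Nash} over unit balls gives
\[
\sum_j|\la f_1,\psi_j\ra|^2\sum_w\la\xi-w\RE\lambda_j\ra^{-n}\lesssim\la\xi\ra^{\gamma\vartheta}\mathcal N(f_1)^2 .
\]
By \eqref{red2} and the Cauchy--Schwarz inequality in $j$ and $\xi$, it follows that
\[
\int_S\la\xi\ra^{-\gamma\vartheta/2}\omega^2|\hat g|\,d\xi\lesssim|S|^{1/2}\mathcal N(f_1)\|f_2\|_2 .
\]
Now apply Proposition \ref{radial} with $\kappa=1/2$ and $b=\gamma\vartheta/2$. Its exponent is then $r/d$. Since $\frac rd+\frac\vartheta2(1-\frac rd)=\vartheta$, we obtain from \eqref{red3} that
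\begin{equation}\label{offdiagonal}
|\la T_\nu f_1,f_2\ra|\lesssim\la\nu\ra^{\gamma\vartheta}\big(\|f_1\|_1\|f_2\|_1\big)^{r/d}\big(\mathcal N(f_1)\|f_2\|_2\big)^{1-r/d}.
\end{equation}

Let $f$ be bounded. As in Keel and Tao \cite[Lemma 5.1]{KT}, write $f=\sum_{l\in\mathbb Z}c_lf^{(l)}$, where $|f^{(l)}|\lesssim2^{-l/p'}$, the support of $f^{(l)}$ has measure $O(2^l)$, and $\|c\|_{\ell^{p'}}\lesssim\|f\|_{p'}$. Then
\[
\|f^{(l)}\|_1\lesssim2^{l/p},\qquad\|f^{(l)}\|_2\lesssim2^{-l\vartheta/2},\qquad\mathcal N(f^{(l)})\lesssim1 .
\]
We have $\frac\vartheta2(1-\frac rd)=\frac{2r}{dp}$. So \eqref{offdiagonal} and the self-adjointness of $T_\nu$ give
\[
|\la T_\nu f^{(l)},f^{(l')}\ra|\lesssim\la\nu\ra^{\gamma\vartheta}\,2^{-|l-l'|\,r/(dp)}.
\]
Summing over $l,l'$ and using $p'\le2$, we find
\[
\|\Pi_\nu f\|_2^2\lesssim\la\nu\ra^{\gamma\vartheta}\|c\|_{\ell^2}^2\lesssim\la\nu\ra^{2\sigma(p)}\|f\|_{p'}^2 .
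\]
The theorem follows by duality. \qed

\subsection{Proof of Theorem \ref{general}}
At a point $x$ of the positive chamber, some simple root is $\gtrsim|x|$, and so is every positive root that involves it. Hence \eqref{pointwise} gives
\begin{equation}\label{isotropic}
\omega(\xi)^2|j_\xi(x)|\lesssim|\xi|^{2\gamma}(1+|\xi||x|)^{-\tau}.
\end{equation}
Let $\chi$ be a radial cutoff on $\fp$ that equals $1$ on the unit ball, and let $t>0$. By \eqref{volume}, with the two variables interchanged, the Fourier transform of $\chi(\cdot/t)j_\xi$ is bounded by a constant times $t^d\tw(t\xi)^{-2}\le t^r\omega(\xi)^{-2}$. Splitting $j_\xi$ with this cutoff, we obtain for invariant $g$
\begin{equation}\label{split}
\omega(\xi)^2|\hat g(\xi)|\lesssim t^r\|\hat g\|_{L^1(\fp)}+\la\xi\ra^{2\gamma-\tau}t^{-\tau}\int_{|Y|\ge t}|g|\,dY .
\end{equation}

Let $\vartheta_1=r/(r+\tau)$ and $p_1=2/(1-\vartheta_1)=2+2r/\tau$. Then $p_1\ge p_c$ and $(2\gamma-\tau)\vartheta_1=2\sigma(p_1)$. Optimizing in $t$ and using Lemma \ref{reduction}, we get
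\[
\|\Pi_\nu f\|_2\lesssim\la\nu\ra^{\sigma(p_1)}\|f\|_1^{\vartheta_1}\|f\|_2^{1-\vartheta_1}.
\]
By duality, $\Pi_\nu$ maps $L^2$ to $L^{p_1,\infty}$ with norm $O(\la\nu\ra^{\sigma(p_1)})$. Interpolation with the case $p=\infty$ gives \eqref{projector} for $p>p_1$.

For the excluded spaces of types $E_6$, $E_7$ and $E_8$, the number $2\tau$ equals $16$, $27$ and $57$ respectively. For those of type $F_4$ it is at least $15$. In every case $p_1\le7/2$. \qed

\section{Bilinear estimates}\label{bilin}

In this section $M$ is of compact type, and we prove Theorem \ref{bilinear}. We begin with a local mass bound that does not depend on the spectral parameter.

\begin{lem}\label{mass}
If $f$ is a joint eigenfunction, then $\int_{B(x,t)}|f|^2\lesssim t^r\|f\|_2^2$ for all $x\in M$ and $t>0$.
\end{lem}
\begin{proof}
Let $F\in L^2(M)$ be supported in $B(x,t)$. The function $g$ of Lemma \ref{reduction}, with $f_1=f_2=F$, is supported in $|Y|\le2t$. Thus \eqref{split}, with $3t$ in place of $t$, gives $\omega^2|\hat g|\lesssim t^r\|F\|_2^2$. By \eqref{majorant} and \eqref{red3}, we get $\|\Pi_\nu F\|_2^2\lesssim t^r\|F\|_2^2$ for all $\nu$. The lemma is the dual statement.
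\end{proof}

\begin{proof}[Proof of Theorem \ref{bilinear}]
Assume that $\nu=\nu_2$ is the smaller parameter. Since $S_\nu f_2=H_\nu(\nu)f_2$ and $|H_\nu(\nu)|\ge1/2$, it suffices to bound the norm on $L^2(M)$ of the operator $f_1S_\nu$. Its square is the norm of $f_1T_\nu\overline{f_1}$. By Schur's test, this is at most
\[
\sup_x\int_M|T_\nu(x,y)|\,|f_1(y)|^2dy ,
\]
where $T_\nu(x,y)$ denotes the kernel of $T_\nu$. Fourier inversion, \eqref{kernel} and \eqref{isotropic} give
\[
|T_\nu(x,y)|\lesssim N^{d-r}(1+N\dist(x,y))^{-\tau}.
\]
By Lemma \ref{mass}, the supremum is therefore at most a constant times
\[
\|f_1\|_2^2\sum_tN^{d-r}(Nt)^{-\tau}t^r=N^{d-2r}\|f_1\|_2^2\sum_t(Nt)^{r-\tau},
\]
where $t$ runs over dyadic numbers with $1/N\le t\lesssim1$. The last sum is $O(1)$ if $\tau>r$, and $O(\log N)$ if $\tau=r$.
\end{proof}

\section{Applications}\label{apps}

Zhang \cite{Zha} proved scale-invariant Strichartz estimates on compact symmetric spaces for $p\ge2+8/r$. He also proved the corresponding Laplace eigenfunction bounds for $r\ge5$ and $p>2+8/(r-4)$. On an irreducible space $d-r\ge r(r+1)/2$, so
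\[
p_c=2+\frac{4r}{d-r}\le2+\frac8{r+1}.
\]
Since Theorem \ref{main} covers all spectral parameters, it can be summed over the spectrum. This enlarges both ranges, with an $\eps$-loss when $r\le4$. We do not claim that the new ranges are optimal.

\begin{cor}
Let $M$ be irreducible, of compact type, of rank $r\ge2$, and not excluded. Let $\Delta_M$ be its Laplacian and let $N\ge1$. Take any $\eps>0$ if $r\le4$, and $\eps=0$ if $r\ge5$.
\begin{enumerate}
\item If $\Delta_Mf=-N^2f$, then $\|f\|_p\lesssim N^{\frac{r-2}2+\sigma(p)+\eps}\|f\|_2$ for $2\le p\le\infty$. For $p\ge p_c$ the exponent is $\frac{d-2}2-\frac dp+\eps$. For $r=2$ it is optimal, up to $\eps$, for every $p$.
\item If $f$ is a combination of eigenfunctions of $-\Delta_M$ with eigenvalues at most $N^2$, then for $p\ge p_c$,
\[
\|e^{it\Delta_M}f\|_{L^p([0,1]\times M)}\lesssim N^{\frac d2-\frac{d+2}p+\eps}\|f\|_2 .
\]
\end{enumerate}
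\end{cor}
\begin{proof}
Write $f=\sum f_\lambda$ as a sum of joint eigenfunctions with distinct parameters. The parameters lie in a translate of the weight lattice, and the Laplace eigenvalue is $|\rho|^2-|\lambda|^2$. After scaling the metric, $|\lambda|^2$ is a positive definite rational quadratic form. By the classical bound for representations by such a form, recalled in \cite[Section 4]{Zha}, each eigenvalue of size at most $N^2$ arises from $O(N^{r-2+2\eps})$ parameters. The first bound follows from Theorem \ref{main} and the Cauchy--Schwarz inequality. Its optimality for $r=2$ follows from the examples in \cite{Mar}.

For the second bound, the flow is periodic in $t$. Fix $x\in M$. Over one period we have
\[
\|e^{it\Delta_M}f(x)\|_{L^p_t}\lesssim N^{\frac r2-\frac2p+\eps}\Big(\sum_\lambda|f_\lambda(x)|^2\Big)^{1/2}.
\]
For $p=2$ this follows from Parseval's identity and the same count. For $p=\infty$ it holds because there are $O(N^r)$ parameters, and the other cases follow by interpolation. Take the $L^p$ norm in $x$, and apply Minkowski's inequality and Theorem \ref{main}. The resulting exponent is $\frac r2-\frac2p+\sigma(p)+\eps=\frac d2-\frac{d+2}p+\eps$.
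\end{proof}

\end{document}
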